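\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gen}{\mathrm{Gen}}
\newcommand{\gon}{\mathrm{gon}}
\newcommand{\diam}{\mathrm{diam}}

\title{Galois action on towers of Riemann surfaces and their spectral gaps
\thanks{AMS Subject Classification: 14H30, 11G32, 58J50, 05C48, 20E08, 20E18.
\newline Key words: Algebraic curves, Galois conjugation, Expanders, Property $(\tau)$, Grigorchuk group, Dessins d'enfants.}}
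\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A family of unramified covers of a curve over $\Qb$ is called an expander if, once $\Qb$ is embedded in $\C$, the first eigenvalues of the resulting hyperbolic surfaces are bounded away from zero. We show that this property depends on the embedding. In each genus $g\geq 6$ we find a curve $C$ over a number field $k$ and a tower of unramified double covers $C_n$ of $C$, defined over $\Qb$, such that $\lambda_1(C_n)$ has the smallest possible order of magnitude, $4^{-n}$, while the conjugate tower $(C_n^\sigma)$ is an expander for almost every $\sigma\in\Gal(\Qb/k)$. The monodromy group of the tower $(C_n)$ is the Grigorchuk group.

It follows that one Galois orbit of dessins d'enfants can contain both a graph of linear diameter and a graph of logarithmic diameter.
\end{abstract}

\section{Introduction and statement of results}

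Let $C$ be a compact Riemann surface of genus $g\geq 2$, with its hyperbolic metric, and let $\lambda_1(C)$ be the first positive eigenvalue of its Laplacian. A sequence of connected unramified covers $C_n\to C$ of degrees $N_n\to\infty$ is said to be an \emph{expander} if
$$
\inf_n \lambda_1(C_n)>0 .
$$
Equivalently, the Fuchsian group $\Gamma\cong\pi_1(C)$ has property $(\tau)$ with respect to the subgroups that uniformise the $C_n$. The sequence is a \emph{tower} if each $C_{n+1}\to C$ factors through $C_n$, and its \emph{monodromy group} is the permutation group induced by $\Gamma$ on the union of the fibres over a base point.

Suppose now that $C$ is defined over a number field $k\subset\Qb\subset\C$ and write $G_k=\Gal(\Qb/k)$. All finite unramified covers of $C$ are defined over $\Qb$, so each $\sigma\in G_k$ transforms the sequence $(C_n)$ into another sequence $(C_n^\sigma)$ of covers of $C$. Passing from one to the other amounts to changing the embedding of $\Qb$ in $\C$.

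Although expansion is an analytic condition, it has consequences which do not depend on the embedding. It forces the gonality of $C_n$ to grow linearly with $N_n$, and this restricts the algebraic points of small degree. This method was used for modular curves by Zograf and Abramovich and was developed in general by Ellenberg, Hall and Kowalski \cite{EHK}, whose criterion starts with the choice of a complex embedding. Ellenberg \cite{El} later asked what meaning expansion could have for a profinite group, in which no discrete subgroup is singled out. Implicit in both papers is the following question, which we have not seen answered.

\begin{quote}
\emph{Is expansion an algebraic property of a family of covers? That is, if $(C_n)$ is an expander, must $(C_n^\sigma)$ be one?}
\end{quote}

Its group theoretic counterpart, the independence problem of Lubotzky and Weiss \cite{LW}, is known to have a negative answer: expansion of a family of finite groups may depend on the generators (\cite{ALW}, see also \cite{Ka} and \cite{EJ}). Those examples do not decide the question above, because nothing ensures that an infinite sequence of changes of generators is induced by a field automorphism. In this paper we answer it in the negative.

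\subsection{The spectral gap of conjugate towers}

We write $A\asymp B$ when $A/B$ lies between two positive constants independent of $n$. For a cover of degree $N$ of a fixed surface the order of magnitude of $\lambda_1$ lies between $N^{-2}$ and $1$ (see \ref{graphs}). We will show that both extremes occur in one Galois orbit. Namely, for each $g\geq 6$ we will find a curve $C$ of genus $g$ over a number field $k$ and a tower of double covers $C=C_0\leftarrow C_1\leftarrow\cdots$ such that (Theorem \ref{main})

\begin{itemize}
\item The monodromy group of $(C_n)$ is the Grigorchuk group and $\lambda_1(C_n)\asymp 4^{-n}$.
\item $(C_n^\sigma)$ is an expander for almost every $\sigma\in G_k$, with respect to Haar measure.
\end{itemize}

In particular the weaker \emph{esperantist} condition of \cite{EHK}, which allows $\lambda_1$ to decay like a negative power of $\log N$, is not Galois invariant either. We will also deduce that

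\begin{itemize}
\item The curves $C_n$ have gonality $\asymp 2^n$ (Corollary \ref{gonality}).
\item There are Galois conjugate dessins d'enfants with $N$ edges, $N$ arbitrarily large, whose diameters are of order $N$ and $\log N$ respectively (Corollary \ref{dessins}).
\end{itemize}

There are two things that we do not prove. Our covers are not normal, and their fields of definition grow with $n$. Thus the question is settled here for families over $\Qb$, which is the setting of the gonality bound, but not for families defined over one number field, which is the setting of the diophantine applications in \cite{EHK}.

\subsection{Galois orbits of monodromy representations}

The curves $C$ we use are \emph{monodromically full}, that is, the Galois action on their pro-$2$ fundamental group contains that of the mapping class group. Curves of this kind have been studied by Hoshi \cite{Ho}. For them we will prove that

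\begin{itemize}
\item Any two dense subgroups of a pro-$2$ group, each generated by fewer than $g$ elements, are the monodromy groups of two Galois conjugate towers (Theorem \ref{anygroup}).
\item Let $\rho$ be a representation of $\Gamma$ onto such a subgroup which factors through a handlebody. Then, once their classes modulo the Frattini subgroup are prescribed to be those of $\rho$, the values of a random Galois conjugate of $\rho$ on $g$ of the standard generators are independent and Haar distributed (Theorem \ref{equidistribution}).
\end{itemize}

The remaining ingredient is the following fact (Theorem \ref{random}).

\begin{itemize}
\item For $g\geq 6$, almost every $g$-tuple of topological generators of the closure of the Grigorchuk group turns the levels of the binary tree into expander graphs.
\end{itemize}

For the full automorphism group of the tree, random generators produce the iterated random $2$-lifts of Bilu and Linial \cite{BL}, and almost sure expansion is a theorem of Glasner \cite{Gl}. The group we need is a null set in that one, and the signs that define its lifts are not independent. Our proof follows the strategy of \cite{BL}: a union bound over connected sets together with an induction that excludes small sets.

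\section{Preliminaries}

\subsection{Covers and Schreier graphs}\label{graphs}

Let $x=(x_1,\dots,x_m)$ be a tuple of permutations of a set $\Omega$ with $N\geq 2$ elements. Its \emph{Schreier graph} has vertex set $\Omega$ and an edge joining $u$ to $x_iu$ for each $u$ and $i$. For $f:\Omega\to\mathbb R$ we put
$$
D(f)=\sum_{i=1}^m\sum_{u\in\Omega}\big(f(x_iu)-f(u)\big)^2,
$$
and we denote by $\lambda(\Omega,x)$ the minimum of $D(f)/\|f\|_2^2$ over the non-zero functions of sum zero. If the graph is connected then
\begin{equation}\label{extremes}
N^{-2}\leq\lambda(\Omega,x)\leq 4m .
\end{equation}
For the lower bound, join a vertex where $|f|$ is maximal to one where $f$ has the opposite sign and apply the Cauchy--Schwarz inequality along the path.

If $x$ acts on a sequence of finite sets $\Omega_n$ we will say that $x$ is \emph{expanding} when $\inf_n\lambda(\Omega_n,x)>0$. Adding entries to an expanding tuple leaves it expanding. Moreover, by the triangle inequality, this property depends only on the group generated by $x$.

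We fix a point $p\in C$ and a standard presentation
$$
\Gamma=\pi_1(C,p)=\Big\langle \alpha_1,\beta_1,\dots,\alpha_g,\beta_g \ : \ \prod_i \alpha_i\beta_i\alpha_i^{-1}\beta_i^{-1}=1\Big\rangle .
$$
The link between surfaces and graphs is the following result (\cite{Br}, \cite{Bu}, see also \cite{Man}).

\medskip

\textbf{The Brooks--Burger comparison:} There is a constant $\kappa>0$ such that, for each connected unramified cover $C'\to C$ of finite degree $\geq 2$,
$$
\kappa^{-1}\lambda(\Omega,x)\leq\lambda_1(C')\leq\kappa\,\lambda(\Omega,x),
$$
where $\Omega$ is the fibre over $p$ and $x$ is the tuple of permutations induced by the standard generators.

\medskip

We will denote by $\Aut^+(\Gamma)$ the group of orientation preserving automorphisms of $\Gamma$, which is the mapping class group of $(C,p)$. It acts on $H^1(\Gamma,\F_2)$ through the whole symplectic group of the cup product (see \cite{FM}, Chapters 6 and 8). We will also use the epimorphism
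$$
h:\Gamma\longrightarrow F_g
$$
onto the free group which kills the $\beta_i$ and sends the $\alpha_i$ to a basis. It is induced by the inclusion of $C$ in a handlebody. By a classical theorem (\cite{Mc}) every automorphism $\psi$ of $F_g$ lifts, that is,
\begin{equation}\label{lift}
\psi\circ h=h\circ\widetilde\psi \quad\text{for some }\widetilde\psi\in\Aut^+(\Gamma).
\end{equation}
(The orientation can be corrected by a reflection of the handlebody which acts trivially on $F_g$.)

\subsection{The Grigorchuk group}\label{grigorchuk}

From now on $\Omega_n=\{0,1\}^n$ is the set of binary words of length $n$, that is, the $n$-th level of the rooted binary tree $T$. The group $\Aut(T)$ is a pro-$2$ group. The \emph{Grigorchuk group} $\G<\Aut(T)$ is generated by the involutions $a,b,c,d$ defined recursively by
$$
\begin{array}{llll}
a(0w)=1w, & b(0w)=0a(w), & c(0w)=0a(w), & d(0w)=0w,\\
a(1w)=0w, & b(1w)=1c(w), & c(1w)=1d(w), & d(1w)=1b(w).
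\end{array}
$$
We will use the following well-known facts (see \cite{Gr} and \cite{Ha}, Chapter VIII).

\begin{enumerate}
\item One has $d=bc$. The group $\G$ is an infinite torsion group of intermediate growth, hence amenable, and it is transitive on each $\Omega_n$.
\item For every word $v$ the automorphism $t_v$ which sends $vw$ to $v\,(ab)^2(w)$, and fixes the words that do not begin with $v$, lies in $\G$. This is because the normal closure $K$ of $(ab)^2$ contains the product $K\times K$ acting on the two halves of the tree.
\end{enumerate}

The element $(ab)^2$ fixes the first letter of a word and acts on the two halves of the tree as $ca$ and $ac$. Therefore it always changes the second letter.

For $n\geq 1$ we call the subsets $\{v0,v1\}$ of $\Omega_n$ its \emph{blocks}, and we regard the one-point set $\Omega_0$ as a block too. Taking $t=t_v$, or $t=a$ when $n=0$, we obtain

\begin{lemma}\label{flip}
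For each block $B\subset\Omega_n$ there is an element $t\in\G$ which acts trivially on $\Omega_n$, interchanges $u0$ and $u1$ for all $u\in B$, and fixes the other points of $\Omega_{n+1}$.
\end{lemma}

We will denote by $\overline\G$ the closure of $\G$ in $\Aut(T)$.

\subsubsection{An explicit tower}\label{tower}

Let $g\geq 3$ and let $\rho_0:\Gamma\to\G$ be the epimorphism which sends $\alpha_1,\alpha_2,\alpha_3$ to $a,b,c$ and the remaining standard generators to the identity. Note that $\rho_0$ factors through $h$. The action of $\Gamma$ on $\Omega_n$ defines a connected cover $C_n\to C$ of degree $2^n$, and deleting the last letter defines double covers $C_{n+1}\to C_n$. We will call $(C_n)$ the \emph{Grigorchuk tower} of $C$.

\begin{lemma}\label{path}
Up to loops and multiple edges, the Schreier graph of $(a,b,c)$ on $\Omega_n$ is a path with $2^n$ vertices. Moreover $\lambda_1(C_n)\asymp 4^{-n}$.
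\end{lemma}

\begin{proof}
The first statement is well known (\cite{BG}). Each of $b$ and $c$ either fixes a word or changes only the letter that follows its first $0$. So every vertex has at most two neighbours other than itself, and $11\cdots1$ has only one. A connected graph with these properties is a path.

Number the vertices $1,\dots,N=2^n$ along the path and let $f(j)=j-(N+1)/2$. Then $D(f)\leq 3N$ and $\|f\|_2^2=N(N^2-1)/12$. Together with (\ref{extremes}) and the Brooks--Burger comparison this gives the second statement.
\end{proof}

\subsection{Monodromically full curves}\label{full}

Let $(C,p)$ be defined over a number field $k\subset\Qb$ and let $\Pi$ be the pro-$2$ completion of $\Gamma$. This is the maximal pro-$2$ quotient of the algebraic fundamental group of $C_{\Qb}$, so the rational point $p$ provides a continuous homomorphism
$$
\varphi:G_k\longrightarrow\Aut(\Pi).
$$
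We will not distinguish between a homomorphism $\rho$ from $\Gamma$ to a pro-$2$ group $P$ and its continuous extension to $\Pi$. If a cover of $C$ is defined by $\rho$ and an action of $P$ on a finite set, then its conjugate by $\sigma\in G_k$ is defined by the same action and the homomorphism
\begin{equation}\label{conjugate}
\rho^\sigma=\rho\circ\varphi(\sigma)^{-1}.
\end{equation}

We will say that $(C,p)$ is \emph{monodromically full} if $\varphi(G_k)$ contains the image of $\Aut^+(\Gamma)$ in $\Aut(\Pi)$. This is a pointed version of the notion studied in \cite{Ho}. The existence of such curves is a known consequence of Serre's form of Hilbert's irreducibility theorem (\cite{Se}, 10.6). We include the proof of the version we need. Here and in the sequel $\Phi(P)$ denotes the Frattini subgroup of $P$.

\begin{proposition}\label{existence}
For each $g\geq 2$ there is a monodromically full pointed curve of genus $g$ over some number field.
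\end{proposition}

\begin{proof}
Let $S$ be the scheme over $\Z[1/2]$ that parametrises smooth tricanonically embedded curves of genus $g$ with a marked point. It is smooth and of finite type, and $S(\C)$ is connected (\cite{DM}). Being a $PGL_{5g-5}$-torsor over the moduli stack of pointed curves, $S(\C)$ has a fundamental group which maps onto $\Aut^+(\Gamma)$.

The pro-$2$ fundamental groups of the geometric fibres of the universal curve form a local system on $S$ (\cite{SGA}, Expos\'e XIII). Let $A<\Aut(\Pi)$ be the image of the resulting representation of the algebraic fundamental group of $S$, and let $A_1$ be the kernel of the action of $A$ on $\Pi/\Phi(\Pi)$. This is an open normal pro-$2$ subgroup of $A$.

The fundamental group of a connected scheme which is flat and of finite type over $\Z$ has only finitely many open subgroups of each index (\cite{HH}). Hence $A_1$ has finitely many open subgroups of index $2$, and $\Phi(A_1)$ is open and normal in $A$. If a closed subgroup $B<A$ maps onto $A/\Phi(A_1)$ then $(B\cap A_1)\Phi(A_1)=A_1$, so $B$ contains $A_1$ and therefore $B=A$.

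Now let $Y\to S_\Q$ be the connected Galois cover with group $A/\Phi(A_1)$. Choose an \'etale map from a dense open subset of $S_\Q$ to an affine space. Hilbert's irreducibility theorem, applied to the composite map from $Y$, yields a closed point $s\in S_\Q$ whose fibre in $Y$ is connected. Let $k$ be its residue field and $(C,p)$ the corresponding pointed curve, and use as base point the complex point of $S$ given by an embedding $k\subset\Qb$. Then $\varphi(G_k)$ maps onto $A/\Phi(A_1)$, so it equals $A$, which contains the image of $\Aut^+(\Gamma)$.
\end{proof}

\section{Random generators of $\overline\G$}

\subsection{Nielsen transformations}

For a finitely generated pro-$2$ group $P$ let $\Gen_g(P)\subset P^g$ be the set of $g$-tuples that generate $P$ topologically. It is a union of cosets of $\Phi(P)^g$. The group $\Aut(F_g)$ acts on $P^g=\Hom(F_g,P)$ by Nielsen transformations, which preserve both $\Gen_g(P)$ and the Haar measure. The first part of the next lemma is a special case of a theorem of Dunwoody \cite{Du}.

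\begin{lemma}\label{nielsen}
Suppose that $P$ can be topologically generated by fewer than $g$ elements. Then
\begin{enumerate}
\item $\Aut(F_g)$ is transitive on $\Gen_g(P/N)$ for every open normal subgroup $N$.
\item An $\Aut(F_g)$-invariant Borel subset of $\Gen_g(P)$ of positive measure has full measure in $\Gen_g(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $y_1,\dots,y_r$ be a minimal generating system of $P/N$, so that $r<g$. Suppose that a generating tuple begins with $y_1,\dots,y_j$, where $0\leq j<r$. These entries and $r-j$ others form a basis of the Frattini quotient, hence they generate $P/N$. Any remaining entry can then be turned into $y_{j+1}$ by Nielsen transformations and moved to position $j+1$. In this way we reach a tuple that begins with $y_1,\dots,y_r$, and from there $(y_1,\dots,y_r,1,\dots,1)$.

(2) Let $N\leq\Phi(P)$ be open and normal in $P$. By (1) the cosets of $N^g$ contained in $\Gen_g(P)$ are permuted transitively, so an invariant set has the same density in all of them. Letting $N$ decrease to the trivial group we see, by martingale convergence, that its characteristic function is almost everywhere constant on $\Gen_g(P)$.
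\end{proof}

\subsection{Flat functions}

In this subsection $x=(x_1,\dots,x_6)\in\overline\G^{\,6}$ and $0<\varepsilon<1$ is a constant to be chosen later. For $f:\Omega_n\to\mathbb R$ put
$$
E(f)=\sum_{i=1}^6\sum_{u\in\Omega_n}|f(x_iu)-f(u)| .
$$
We will say that $f$ is \emph{flat} if $f\neq 0$ and $E(f)\leq\varepsilon\|f\|_1$, and that a subset $S$ is flat if its characteristic function $1_S$ is.

Let $\iota$ be the involution of $\Omega_{n+1}$ that changes the last letter. It commutes with the action of $\Aut(T)$. A function on $\Omega_{n+1}$ is \emph{odd} if $f\circ\iota=-f$ and \emph{even} if $f\circ\iota=f$. The even functions are those pulled back from $\Omega_n$, and pulling back doubles each of the quantities $E(f)$, $D(f)$, $\|f\|_1$ and $\|f\|_2^2$. We define
$$
\mathcal B_n=\big\{x\in\overline\G^{\,6} : \text{ there is a flat odd function } \Omega_{n+1}\to\{0,1,-1\}\big\}.
$$
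Whether $x$ lies in $\mathcal B_n$ depends only on its action on $\Omega_{n+1}$. Our first lemma is the usual Cheeger argument, in its version with signs (compare \cite{Tr}).

\begin{lemma}\label{cheeger}
If $x$ lies in none of the sets $\mathcal B_n$ then $\lambda(\Omega_n,x)\geq\varepsilon^2/24$ for all $n\geq 1$.
\end{lemma}

\begin{proof}
Let $f$ be an odd function on $\Omega_{n+1}$. For $t>0$ let $f_t$ be equal to the sign of $f$ where $|f|>t$ and to zero elsewhere. Each $f_t$ is odd with values in $\{0,\pm1\}$, and so
$$
E(f)=\int_0^\infty E(f_t)\,dt\ \geq\ \varepsilon\int_0^\infty\|f_t\|_1\,dt=\varepsilon\|f\|_1 .
$$
We apply this to the odd function $f|f|$. Since $\big|y|y|-z|z|\big|\leq|y-z|(|y|+|z|)$ for real $y$ and $z$, the Cauchy--Schwarz inequality gives
$$
\varepsilon\|f\|_2^2\leq E(f|f|)\leq D(f)^{1/2}\big(24\|f\|_2^2\big)^{1/2}.
$$
Thus $D(f)\geq\frac{\varepsilon^2}{24}\|f\|_2^2$ for odd $f$. The spaces of odd and even functions are orthogonal, complementary and invariant under the $x_i$, so the lemma follows by induction on $n$.
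\end{proof}

\begin{lemma}\label{size}
If $x$ lies in none of $\mathcal B_0,\dots,\mathcal B_{n-1}$ then every flat subset of $\Omega_n$ has at least $n+1$ elements.
\end{lemma}

\begin{proof}
For $n=0$ this only says that flat sets are non-empty. Assume it for $n$, suppose that $x$ lies in none of $\mathcal B_0,\dots,\mathcal B_n$ and let $S\subset\Omega_{n+1}$ be flat. If $S$ and $\iota S$ were disjoint then $1_S-1_{\iota S}$ would be a flat odd function. Hence $S\cap\iota S\neq\emptyset$. Comparing the contributions of each edge we find
$$
E(1_{S\cap\iota S})+E(1_{S\cup\iota S})\leq E(1_S)+E(1_{\iota S})\leq\varepsilon\big(|S\cap\iota S|+|S\cup\iota S|\big),
$$
so one of the sets $S\cap\iota S$ and $S\cup\iota S$ is flat. This set is the preimage of a subset $S'\subset\Omega_n$, which is flat as well. Therefore
$$
n+1\leq|S'|\leq\tfrac12|S\cup\iota S|<|S|,
$$
as required.
\end{proof}

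\begin{lemma}\label{measure}
Put $\theta=\frac14\big(2(12e/\varepsilon)^2\big)^{\varepsilon}$. Then the Haar measure of the set $\mathcal B_n\setminus(\mathcal B_0\cup\dots\cup\mathcal B_{n-1})$ is at most $2^n\sum_{s\geq n+1}\theta^s$.
\end{lemma}

\begin{proof}
We condition on the action of $x$ on $\Omega_n$. This determines the Schreier graph on $\Omega_n$ and whether $x$ lies in $\mathcal B_0\cup\dots\cup\mathcal B_{n-1}$. We assume that it does not, and bound the conditional probability of $\mathcal B_n$. We will use the standard estimate
$$
M_s:=\sum_{j\leq\varepsilon s}\binom{12s}{j}\leq(12e/\varepsilon)^{\varepsilon s}.
$$

1) \emph{Reduction to connected supports.}

Let $f:\Omega_{n+1}\to\{0,\pm1\}$ be flat and odd. Its support is the preimage of a set $S\subset\Omega_n$. Write $f$ as the sum of its restrictions to the preimages of the connected components of the subgraph induced on $S$. No edge joins two of these preimages, so both $E$ and $\|\cdot\|_1$ are additive for this decomposition, and one of the summands is flat. We may therefore assume that $S$ is connected. As $E(|f|)\leq E(f)$, the set $S$ is flat, and Lemma \ref{size} shows that $s=|S|\geq n+1$.

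2) \emph{The number of candidates.}

A connected set $S$ with $s$ elements can be explored from one of its vertices by asking in a fixed order, for each vertex $u\in S$ already found and each of the twelve elements $x_i^{\pm1}$, whether $x_i^{\pm1}u\in S$. The first vertex and the $12s$ answers determine $S$. The number of negative answers is $E(1_S)$, which is at most $\varepsilon s$ if $S$ is flat. Hence there are at most $2^nM_s$ connected flat sets with $s$ elements. They depend only on the action on $\Omega_n$, and each of them corresponds to $2^s$ odd functions with values in $\{0,\pm1\}$.

3) \emph{The probability that a given candidate $f$ is flat.}

Choose a subset $S'\subset S$ containing exactly one point of each block that meets $S$, so that $s/2\leq|S'|\leq s$. Consider the $6|S'|\geq 3s$ equations
\begin{equation}\label{equations}
f\big(x_i(u0)\big)=f(u0),\qquad 1\leq i\leq 6,\quad u\in S',
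\end{equation}
whose right hand sides are non-zero. If the equation $(i,u)$ fails then each of the terms $(i,u0)$ and $(i,u1)$ contributes at least $1$ to $E(f)$. Since $\|f\|_1=2s$, flatness implies that at most $\varepsilon s$ of the equations fail.

Let $t$ be the element which Lemma \ref{flip} attaches to the block of $u$. The substitution $x_i\mapsto x_it$ preserves the Haar measure and the action on $\Omega_n$. It changes the sign of the left hand side of the equation $(i,u)$ and leaves all the other equations untouched. Thus the joint conditional distribution of the left hand sides is invariant under arbitrary changes of sign, and any $q$ prescribed equations hold simultaneously with probability at most $2^{-q}$. There are at most $M_s$ possibilities for the set of failing equations, so $f$ is flat with probability at most $M_s2^{-3s+\varepsilon s}$.

Altogether, the conditional probability of $\mathcal B_n$ is at most
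$$
\sum_{s\geq n+1}2^nM_s\cdot 2^s\cdot M_s2^{-3s+\varepsilon s}\leq 2^n\sum_{s\geq n+1}\theta^s . \qedhere
$$
\end{proof}

\subsection{Almost every generating tuple is expanding}

\begin{theorem}\label{random}
Let $g\geq 6$. Then almost every tuple in $\Gen_g(\overline\G)$ is expanding on the levels $\Omega_n$ of the tree.
\end{theorem}

\begin{proof}
When $\varepsilon\to0$ the number $\theta$ in Lemma \ref{measure} tends to $1/4$, and so
$$
\sum_{n\geq0}2^n\sum_{s\geq n+1}\theta^s=\frac{\theta}{(1-\theta)(1-2\theta)}\longrightarrow\frac23 .
$$
We can therefore fix $\varepsilon$ so that $\bigcup_n\mathcal B_n$ has measure at most $3/4$.

The pro-$2$ group $\overline\G$ is topologically generated by $a,b,c$, so it has at most seven maximal open subgroups, all of index $2$. Hence six random elements fail to generate it with probability at most $7/64$. Since $3/4+7/64<1$, Lemma \ref{cheeger} shows that the expanding tuples in $\Gen_6(\overline\G)$ form a set of positive measure.

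Appending $g-6$ arbitrary entries we get the same conclusion for $\Gen_g(\overline\G)$. The expanding tuples form a Borel set, which is invariant under $\Aut(F_g)$ because Nielsen transformations do not change the group generated by a tuple. Now apply the second part of Lemma \ref{nielsen}.
\end{proof}

\section{Galois action on monodromy representations}

Throughout this section $(C,p)$ is a monodromically full curve of genus $g$ over $k$, and $P$ is a pro-$2$ group whose minimal number $r$ of topological generators is less than $g$. We call $\rho:\Gamma\to P$ a \emph{handlebody representation} if it factors through $h$ and has dense image. From (\ref{lift}) and the first part of Lemma \ref{nielsen} we obtain

\begin{lemma}\label{handlebody}
For every open normal subgroup $N$ of $P$ the handlebody representations $\Gamma\to P/N$ lie in a single orbit of $\Aut^+(\Gamma)$, and hence in a single orbit of $G_k$.
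\end{lemma}

\subsection{The monodromy group is not Galois invariant}

\begin{theorem}\label{anygroup}
Any two handlebody representations $\rho_1,\rho_2:\Gamma\to P$ are Galois conjugate. Consequently, if $\Lambda_1$ and $\Lambda_2$ are dense subgroups of $P$, each generated by at most $g$ elements, there is a tower of covers of $C$ with monodromy group $\Lambda_1$ which has a Galois conjugate with monodromy group $\Lambda_2$.
\end{theorem}

\begin{proof}
Let $N_1\geq N_2\geq\cdots$ be open normal subgroups of $P$ with trivial intersection. The sets
$$
\{\sigma\in G_k:\ \rho_1^\sigma\equiv\rho_2 \bmod N_j\}
$$
are closed and nested, and they are non-empty by Lemma \ref{handlebody}. As $G_k$ is compact they have a common element $\sigma$, and then $\rho_1^\sigma=\rho_2$. For the second statement choose $\rho_i$ with image $\Lambda_i$ and take the covers defined by the sets $P/N_j$.
\end{proof}

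\begin{example}
By a theorem of Ab\'ert \cite{Ab} almost every triple of elements of $\overline\G$ generates a free group of rank three, so $\overline\G$ has a dense subgroup isomorphic to $F_3$. Hence, for $g\geq 4$, the Grigorchuk tower of $C$, whose monodromy group is an amenable torsion group, has a Galois conjugate with free monodromy group.
\end{example}

\subsection{The distribution of a Galois orbit}

Theorems \ref{random} and \ref{anygroup} already show that, for $g\geq 6$, some conjugate of the Grigorchuk tower is an expander. To prove that almost all of them are, we must deal with conjugates which do not factor through $h$.

Fix a handlebody representation $\rho:\Gamma\to P$. Let
$$
\OO=\{\rho^\sigma:\sigma\in G_k\}
$$
be its Galois orbit and $\nu$ the image on $\OO$ of the Haar probability measure of $G_k$. The group $\varphi(G_k)$ acts transitively on $\OO$ by composition and preserves $\nu$. In particular $\Aut^+(\Gamma)$ preserves $\OO$ and $\nu$. The subset
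$$
\OO_0=\{\eta\in\OO:\ \eta\equiv\rho \bmod\Phi(P)\}
$$
has positive measure.

Let $V=\Hom(\Pi,\F_2)=H^1(\Gamma,\F_2)$. The cup product on $V$ is that of the \'etale cohomology of $C_{\Qb}$, so it is preserved by $G_k$. For $\eta\in\OO$ we put
$$
I(\eta)=\eta^*\Hom(P,\F_2)\subset V .
$$
The space $I(\rho)$ is contained in $L=h^*\Hom(F_g,\F_2)$, which is isotropic since $F_g$ is free. Hence every $I(\eta)$ is isotropic of dimension $r$. The next lemma uses the trivial handles of a representation in the manner of Dunfield and Thurston \cite{DT}.

\begin{lemma}\label{twist}
Let $N\leq\Phi(P)$ be an open normal subgroup of $P$ and let $z\in\Phi(P)/N$ be an element of order $2$ which is central in $P/N$. Then, for all $\eta\in\OO$ and $\chi\in I(\eta)^\perp$, the homomorphism
$$
\eta z^\chi:\Gamma\to P/N,\qquad\gamma\mapsto\eta(\gamma)z^{\chi(\gamma)},
$$
is the reduction modulo $N$ of an element of $\OO$.
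\end{lemma}

\begin{proof}
For $\psi\in\varphi(G_k)$ we have $I(\eta\circ\psi)^\perp=\psi^*\big(I(\eta)^\perp\big)$ and $(\eta z^\chi)\circ\psi=(\eta\circ\psi)z^{\chi\circ\psi}$. It is therefore enough to treat one element $\eta$ of $\OO$.

By Lemma \ref{handlebody} we can choose $\eta$ so that, modulo $N$, it sends $\alpha_1,\dots,\alpha_r$ to a minimal generating system of $P/N$ and all the other standard generators to the identity. Then $I(\eta)$ is spanned by the classes dual to $\alpha_1,\dots,\alpha_r$, and
$$
I(\eta)^\perp=\{\chi\in V:\ \chi(\beta_1)=\dots=\chi(\beta_r)=0\}.
$$
For such a $\chi$ the homomorphism $\eta z^\chi$ kills $\beta_1,\dots,\beta_r$ and sends $\alpha_i$ and $\beta_i$ into $\langle z\rangle$ for $i>r$. It is onto because $z$ lies in the Frattini subgroup.

The Dehn twists $\alpha_i\mapsto\alpha_i\beta_i$ and $\beta_i\mapsto\beta_i\alpha_i$, each of which fixes the remaining generators, belong to $\Aut^+(\Gamma)$. For $i>r$ they act on the pair of values at $\alpha_i,\beta_i$ as generators of $SL_2(\F_2)$, so we can use them to make the value at $\beta_i$ trivial. Thus $\eta z^\chi$ is in the $\Aut^+(\Gamma)$-orbit of a handlebody representation, and the result follows from Lemma \ref{handlebody}.
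\end{proof}

\begin{theorem}\label{equidistribution}
\begin{enumerate}
\item $\OO$ is the union of finitely many translates of $\OO_0$ by elements of $\Aut^+(\Gamma)$.
\item The map $\eta\mapsto(\eta(\alpha_1),\dots,\eta(\alpha_g))$ sends the normalised restriction of $\nu$ to $\OO_0$ to the normalised Haar measure of the open set
$$
\rho(\alpha_1)\Phi(P)\times\dots\times\rho(\alpha_g)\Phi(P)\subset\Gen_g(P).
$$
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Identify $P/\Phi(P)$ with $\F_2^r$. The reduction of $\eta\in\OO$ modulo $\Phi(P)$ is then an ordered basis of the isotropic subspace $I(\eta)$. By Witt's theorem the symplectic group of $V$, and hence $\Aut^+(\Gamma)$, is transitive on the finite set of ordered bases of $r$-dimensional isotropic subspaces.

(2) Choose a chain $\Phi(P)=N_0>N_1>\cdots$ of open normal subgroups of $P$, with trivial intersection, such that $[N_j:N_{j+1}]=2$. Let $\mu_j$ be the distribution of $(\eta(\alpha_i))_i$ modulo $N_j$ for $\eta\in\OO_0$. We must show that $\mu_j$ is uniform on $\prod_i\rho(\alpha_i)N_0/N_j$. This is clear for $j=0$.

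Assume it for $j$ and let $z$ be the generator of $N_j/N_{j+1}$, which is central in $P/N_{j+1}$. Let $R$ be the finite set of reductions modulo $N_{j+1}$ of elements of $\OO_0$. The measure induced on $R$ is uniform, because $\varphi(G_k)$ is transitive on the reductions of all the elements of $\OO$.

For $\eta\in\OO_0$ we have $I(\eta)=I(\rho)\subset L$, and so $L\subset I(\eta)^\perp$. By Lemma \ref{twist}, multiplication by $z^\chi$ permutes $R$ for every $\chi\in L$. The values $\chi(\alpha_1),\dots,\chi(\alpha_g)$ of such a $\chi$ are arbitrary, hence $\mu_{j+1}$ is invariant under translation by $\langle z\rangle^g$. As it projects to the uniform measure $\mu_j$, it is uniform.
\end{proof}

\section{The spectral gap is not Galois invariant}

We can now put together the results of the last two sections. The curves in the next statement exist by Proposition \ref{existence}.

\begin{theorem}\label{main}
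Let $(C,p)$ be a monodromically full curve of genus $g\geq 6$ over a number field $k$ and let $(C_n)$ be its Grigorchuk tower. Then
\begin{enumerate}
\item The monodromy group of $(C_n)$ is $\G$ and $\lambda_1(C_n)\asymp4^{-n}$.
\item For almost every $\sigma\in G_k$ one has $\inf_n\lambda_1(C_n^\sigma)>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) follows from the construction in \ref{tower} and Lemma \ref{path}.

(2) We apply Theorem \ref{equidistribution} to $P=\overline\G$ and $\rho=\rho_0$. Let $\mathcal E\subset\OO$ be the set of those $\eta$ for which the tuple $(\eta(\alpha_1),\eta(\beta_1),\dots,\eta(\alpha_g),\eta(\beta_g))$ is expanding on the levels of the tree.

By Theorem \ref{random} and the second part of Theorem \ref{equidistribution}, for almost every $\eta\in\OO_0$ the shorter tuple $(\eta(\alpha_1),\dots,\eta(\alpha_g))$ is already expanding. So $\OO_0\setminus\mathcal E$ is a null set. Membership of $\mathcal E$ depends only on the group $\eta(\Gamma)$, hence $\mathcal E$ is invariant under $\Aut^+(\Gamma)$. The first part of Theorem \ref{equidistribution} now gives $\nu(\mathcal E)=1$.

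Finally, by (\ref{conjugate}) the tower $(C_n^\sigma)$ is defined by $\rho_0^\sigma$, and the Brooks--Burger comparison shows that it is an expander whenever $\rho_0^\sigma\in\mathcal E$.
\end{proof}

\begin{remark}
The covers $C_n\to C$ cannot all be defined over one finite extension $k'$ of $k$. Otherwise $G_{k'}$ would be a set of positive measure on which the second statement fails.
\end{remark}

\subsection{Gonality and dessins d'enfants}

The \emph{gonality} $\gon(X)$ of a curve is the least degree of a non-constant map $X\to\mathbb P^1$ over $\C$. It is a Galois invariant, and Yang and Yau \cite{YY} proved that
$$
\lambda_1(X)\,\mathrm{Area}(X)\leq8\pi\,\gon(X).
$$
Applied to $C_n$ this inequality says nothing, since its left hand side tends to zero. Applied to a conjugate it gives the correct order of magnitude.

\begin{corollary}\label{gonality}
In the situation of Theorem \ref{main} one has $\gon(C_n)\asymp2^n$.
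\end{corollary}

\begin{proof}
Clearly $\gon(C_n)\leq2^n\gon(C)$. Choose $\sigma$ such that $(C_n^\sigma)$ is an expander. The area of $C_n^\sigma$ is $4\pi(g-1)2^n$, so
$$
\gon(C_n)=\gon(C_n^\sigma)\geq(g-1)2^{n-1}\lambda_1(C_n^\sigma). \qedhere
$$
\end{proof}

We note that, for a general complex base curve, the gonality of covers with small $\lambda_1$ can also be studied by degeneration; see \cite{Sc} for cyclic covers. Here the base is a fixed curve over a number field.

Our last result expresses Theorem \ref{main} in combinatorial terms. The \emph{dessin d'enfant} of a map $\beta:X\to\mathbb P^1$ branched only over $0,1,\infty$ is the embedded graph $\beta^{-1}([0,1])$, and $\Gal(\Qb/\Q)$ acts on dessins through its action on the pairs $(X,\beta)$.

\begin{corollary}\label{dessins}
There are dessins $\mathcal D_n$ with $N_n\to\infty$ edges and bounded vertex degrees, and an element $\sigma\in\Gal(\Qb/\Q)$, such that the diameters of the underlying graphs satisfy
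$$
\diam(\mathcal D_n)\asymp N_n\qquad\text{and}\qquad\diam(\mathcal D_n^\sigma)\asymp\log N_n .
$$
\end{corollary}

\begin{proof}
Let $C$ be as in Theorem \ref{main}. By Belyi's theorem \cite{Be} there is a map $\beta:C\to\mathbb P^1$ branched only over $0,1,\infty$ and defined over a finite extension $k'$ of $k$. Let $\mathcal D_n$ be the dessin of the composition $C_n\to C\to\mathbb P^1$. It has $N_n=2^n\deg\beta$ edges. As $G_{k'}$ has positive measure in $G_k$, we can choose $\sigma\in G_{k'}$ such that $(C_n^\sigma)$ is an expander.

The graphs $\mathcal D_n$ and $\mathcal D_n^\sigma$ are the preimages of $\mathcal D_0$ in $C_n$ and $C_n^\sigma$, and $\pi_1(\mathcal D_0)$ maps onto $\Gamma$. Collapsing the lifts of a spanning tree of $\mathcal D_0$ turns them into the Schreier graphs of $\rho_0$ and $\rho_0^\sigma$ with respect to a fixed generating system of $\Gamma$. Neither this operation nor a change of generators alters the order of magnitude of the diameter. The first estimate therefore follows from Lemma \ref{path}. The second holds because expander graphs of bounded degree have logarithmic diameter.
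\end{proof}

\end{document}
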